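\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}\newcommand{\bc}{\mathbf c}
\newcommand{\bff}{\mathbf f}\newcommand{\bi}{\mathbf i}\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}\newcommand{\ii}{\mathrm i}\newcommand{\reg}{\mathrm{reg}}
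\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\coker}{coker}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Categorical Kac--Moody actions and stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\fg$ be a symmetrisable Kac--Moody algebra, and let $\cL$ be the minimal categorification of an integrable highest weight module, over any field. For each weight $\mu$ we construct a holomorphic family of Bridgeland stability conditions on $D^b(\cL_\mu)$, parametrised by the universal cover of the regular part of the complexified Tits cone. The central charge is an explicit rational function, and the Rickard complexes act as deck transformations. This applies in particular to all blocks of symmetric groups.

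As a consequence, half twists are perverse equivalences whose perversity is the order of a pole of the central charge. In finite type, every braid which rotates a point of the parameter space permutes the stable objects at that point. The t-exactness of $\Theta_{w_0}$ is the case of a rotation by $\pi$.
\end{abstract}

\section{Introduction}

An $\mathfrak{sl}_2$-categorification comes with a derived equivalence between opposite weight categories, the Rickard complex. Chuang and Rouquier used it to prove Brou\'e's conjecture for symmetric groups \cite{CR}. A categorical representation of a Kac--Moody algebra $\fg$ \cite{KL,Rou} has one Rickard complex $\Theta_i$ for each simple root, and Cautis and Kamnitzer established the braid relations in simply-laced type \cite{CK}. In finite simply-laced type, Halacheva, Licata, Losev and Yacobi showed that the half twist $\Theta_{w_0}$ is t-exact up to shift on a simple categorification and perverse in general. From this they obtained the cactus group action on crystals \cite{HLLY}.

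The braid group is the fundamental group of $\fh^\reg/W$, and the half twist is a rotation of $\fh^\reg$ by $\pi$. One would like the weight categories to carry a structure which varies over $\fh^\reg$ itself, and whose monodromy accounts for these theorems. Anno, Bezrukavnikov and Mirkovi\'c proposed a general picture of this kind \cite{ABM}: t-structures attached to real chambers, and related by perverse equivalences, should come from Bridgeland stability conditions over a cover of the complexified hyperplane complement. For Slodowy slices they constructed such stability conditions near the real locus. They pointed out that this region has the wrong fundamental group, and that perverse filtrations with more than two steps should be harder still.

We realise this picture for minimal categorifications, over the whole parameter space. Let $\fg$ be any symmetrisable Kac--Moody algebra, $\lambda$ a dominant integral weight and $\Bbbk$ any field. Let $\cL_\mu$ be the category of finite-dimensional modules over the cyclotomic KLR algebra $R^\lambda_{\lambda-\mu}$. With $n=\hgt(\lambda-\mu)$, put
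\begin{equation}\label{eq:Z}
Z_x(M)=\sum_{\bi=(i_1,\dots,i_n)}\dim e(\bi)M\ \prod_{k=1}^n\frac1{(\alpha_{i_k}+\dots+\alpha_{i_n})(x)},\qquad x\in\fh,\ M\in\cL_\mu .
\end{equation}
Up to sign this is the map $\overline D$ of Baumann, Kamnitzer and Knutson \cite{BKK}. It computes equivariant multiplicities of Mirkovi\'c--Vilonen cycles, and asymptotic characters in category $\mathcal O$ \cite{LL}.

Let $C\subset\fh_\RR$ be the open dominant chamber. Let $\fh^\reg$ be the set of $x\in\fh$ which lie on no reflection hyperplane and whose real part is in the interior of the Tits cone. In finite type this is the usual regular Cartan. Fix a lift of $C$ to the universal cover $\widetilde\fh^\reg$. The deck group of $\widetilde\fh^\reg\to\fh^\reg/W$ is the Artin braid group $B$ \cite{vdL}. Its generator $\theta_i$ sends $x\in C$ to the end of the path from $x$ to $s_ix$ along which $\alpha_i$ makes a counterclockwise half turn.

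\begin{ThmA}[Theorem \ref{thm:main}]
For every weight $\mu$ there is a unique holomorphic map
\[
\sigma^\mu:\widetilde\fh^\reg\longrightarrow\Stab(D^b(\cL_\mu))
\]
with central charge $Z_x$ such that, over $C$, every module is semistable of phase $0$. It satisfies
\[
\Theta_i\,\sigma^\mu_{\tilde x}\in\CC\cdot\sigma^{s_i\mu}_{\theta_i\tilde x}
\]
for all $i$ and $\tilde x$. For $\mu=0$ we have $\Theta_i\sigma^0_{\tilde x}=\sigma^0_{\theta_i\tilde x}$.
\end{ThmA}

Here $\CC$ acts in the usual way, by rescaling central charges and translating phases, so it does not change the stable objects. All these stability conditions have the support property. For $b\in B$ let $\Theta_b$ be the composite of the $\Theta_i^{\pm1}$ along any word for $b$. We never use the braid relations for these functors.

\begin{ThmB}[Theorems \ref{thm:half} and \ref{thm:gepner}]\
\begin{enumerate}
\item Let $J$ be a subdiagram of finite type. The half twist $\Theta_{w_0^J}$ is a perverse equivalence. Up to a constant, its perversity on a simple module $L$ is the order of the pole of $Z_x(L)$ along the face of $C$ defined by $J$.
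\item Let $\fg$ be of finite type, and suppose that $b\tilde x=e^{\pi\ii t}\tilde x$ with $t\in\RR$. Then $\Theta_b$ maps the $\sigma^\mu_{\tilde x}$-stable objects bijectively onto the $\sigma^{b\mu}_{\tilde x}$-stable objects, and changes all phases by the same amount. For $\mu=0$ this amount is $t\hgt(\lambda)$.
\end{enumerate}
\end{ThmB}

Part (2) for $b=\theta_{w_0}$ is the t-exactness theorem of \cite{HLLY} for minimal categorifications. It also applies to Coxeter elements, and to a lift of every regular element of $W$.

Families of stability conditions with braid monodromy go back to Thomas \cite{Th} and to Bridgeland's work on Kleinian singularities \cite{Br3}. Real variations in the sense of \cite{ABM} have been constructed for subquotients of category $\mathcal O$ \cite{Nan} and for certain noncommutative resolutions \cite{Zh}. For KLR algebras of finite and affine type, Munasinghe and Webster attach steadied quotients to real parameters and relate them by perverse equivalences \cite{MW}. Our ``bounded words'' are taken from their definition. Theorem A supplies stability conditions at complex parameters far from the real locus, where neither the hearts nor the stable objects are known in advance.

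The proof rests on a maximum principle (Section \ref{sec:stab}). For a holomorphic family of stability conditions on a half-plane, the estimates needed to deform the family can be checked on the real boundary. In Section \ref{sec:model} we apply this to a combinatorial model, in which all strands are distinguishable and crossings square to zero, and argue by deletion and contraction. Our half-planes leave the Tits cone, so the model has to handle the walls of imaginary roots as well. Section \ref{sec:KLR} passes from the model to KLR algebras by descent and semistable reduction. Section \ref{sec:mono} identifies the monodromy.

\section{Background on categorical representations}

\subsection{Minimal categorifications}
We use the KLR algebras $R_\beta$ and their cyclotomic quotients $R^\lambda_\beta$ with the conventions of \cite{KK}, for any choice of the polynomials $Q_{ij}$ allowed there. In particular the leading coefficient of $Q_{ij}(u,v)$ in $u$ is a nonzero scalar. We ignore the usual grading. The functor $E_i$ restricts to words ending in $i$, and $F_i$ is its left adjoint. They make $\cL=\bigoplus\cL_\mu$ a categorical representation, and $\bigoplus K_0(\cL_\mu)\otimes\CC$ is the simple module $L(\lambda)$ \cite{KK,We}. Write $\mu_i=\langle h_i,\mu\rangle$ and $\bar s_i=\exp(e_i)\exp(-f_i)\exp(e_i)$.

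We need only the following properties of the Rickard complex.

\begin{Theorem}[{\cite[Theorems 6.4, 6.6]{CR}, \cite[Proposition 8.4]{CRp}}]\label{thm:CR}
The functor $\Theta_i:D^b(\cL_\mu)\to D^b(\cL_{s_i\mu})$ is an equivalence which acts on $K_0$ as $\pm\bar s_i$. It is perverse for the filtration of $\cL_\mu$ by the Serre subcategories $\ker E_i^{k+1}$: on the $k$-th subquotient, $\Theta_i[-k-\min(\mu_i,0)]$ is t-exact.
\end{Theorem}

\subsection{The central charge}
On the zero weight space in finite type, the next identity is the equivariance proved in \cite{BKK}.

\begin{Lemma}\label{lem:equiv}
For $v\in L(\lambda)_\mu$ we have $Z_x(v)=\alpha_i(x)^{\mu_i}Z_{s_ix}(\bar s_iv)$.
\end{Lemma}

\begin{proof}
Let $x$ be generic and put $a=\alpha_i(x)$, $e=\sum_j e_j$. Let $n_x$ be the sum, over all words $\bi$, of $e_{i_1}\cdots e_{i_n}$ times the product in \eqref{eq:Z}. Then $Z_x(v)$ is the highest weight coefficient of $n_xv$, and $(x-e)n_x=n_xx$. Conjugation by $\exp(-af_i)$ takes $x-e$ to $s_ix-e$. Hence $g=n_{s_ix}^{-1}\exp(-af_i)n_x$ satisfies $gx=(s_ix)g$, so $g$ maps $L(\lambda)_\mu$ to $L(\lambda)_{s_i\mu}$. Terms containing some $e_j$ with $j\ne i$ therefore do not contribute, and
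\[
gv=\exp(e_i/a)\exp(-af_i)\exp(e_i/a)v=a^{\mu_i}\bar s_iv .
\]
Now compare highest weight coefficients in $\exp(-af_i)n_xv=n_{s_ix}gv$.
\end{proof}

\section{Families of stability conditions}\label{sec:stab}

\subsection{General definitions}
Each triangulated category $\cD$ below is a full subcategory of a derived category of modules, and has a distinguished bounded t-structure which we call standard. Put $\ell(M)=\dim H^*(M)$, and let $\ch(M)$ be the vector of Euler characteristics of the word spaces of $M$. Central charges are linear functions of $\ch$. The letter $K$ denotes a constant which may change from line to line.

Let $\sigma=(Z,\cP)$ be a stability condition \cite{Br1}, and let $f\ge0$ be a shift-invariant function on objects which is subadditive on triangles. We set
\[
\|f\|_\sigma=\sup\{f(E)/|Z(E)|:\ E\text{ semistable}\}.
\]
For a central charge $Y$ we write $\|Y\|_\sigma$ for the norm of $|Y|$. We always require $\|\ell\|_\sigma<\infty$, which implies the support property. We call $\sigma$ \textbf{real} if $\cP(0)$ is the heart of a bounded t-structure.

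We use the following standard facts \cite[\S\S5--7]{Br1}, \cite[\S9]{Br2}.
\begin{itemize}
\item[(D1)] Lifts of paths of central charges are unique. If $\|Z'-Z\|_\sigma=\epsilon$ is smaller than an absolute constant, then the segment from $Z$ to $Z'$ lifts. Its endpoint $\sigma'$ depends continuously on $(\sigma,Z')$, the two slicings are at distance at most $\epsilon$, and $\|f\|_{\sigma'}=(1+O(\epsilon))\|f\|_\sigma$.
\item[(D2)] Consequently, a lift extends to the end of a path if $\|\ell\|$ stays bounded. Likewise, a uniform limit of paths lifts if the approximating paths have lifts with convergent starting points and uniformly bounded $\|\ell\|$.
\item[(D3)] Stability of an object is an open condition. Suppose a heart has finite length and finitely many simple objects, whose central charges lie in an open half-plane. Then it defines a stability condition, which depends continuously on the central charge.
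\end{itemize}

\subsection{Perverse hearts}
Let $0=\cD_{-1}\subset\cD_0\subset\dots\subset\cD_r=\cD$ be thick subcategories. Let $\cB_k$ be a heart in $\cD_k/\cD_{k-1}$, of finite length and with finitely many simple objects. For $p\in\ZZ^{r+1}$ there is at most one heart $\cH^p$ in $\cD$ which is compatible with the filtration and induces $\cB_k[p_k]$ on the $k$-th subquotient.

We assume either that the $\cD_k$ are admissible, or that the data come from a filtration of the modules over a finite-dimensional algebra by Serre subcategories. Then $\cH^p$ exists, by gluing \cite[\S1.4]{BBD}. (In the second case one glues along idempotents in the unbounded derived category, where the adjoint functors have finite-dimensional cohomology in each degree.) It has finite length, and its simple objects are the intermediate extensions of those of the layers $\cB_k[p_k]$. If $p'-p\in\{0,1\}^{r+1}$ then $\cH^{p'}$ is a tilt of $\cH^p$.

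Put $\delta=1/(4r+4)$. A central charge $Z$ is \textbf{adapted} to $\vartheta\in\RR^{r+1}$ if $Z(L)$ is nonzero, with an argument within $\pi\delta$ of $\pi(\vartheta_k+p_k)$, for every simple object $L$ in the $k$-th layer of $\cH^p$. This is required only for the finitely many $p$ with $\max|p_j|\le\max|\vartheta_j|+3$.

\begin{Lemma}\label{lem:perv}
An adapted pair $(Z,\vartheta)$ determines a stability condition $\tau=(Z,\cP)$, which depends continuously on the pair, with the following property. If $c$ has distance more than $\delta$ from each $\vartheta_k+\ZZ$, then $\cP((c,c+1])=\cH^p$, where $\vartheta_k+p_k\in(c,c+1)$. Moreover $\|f\|_\tau\le K\max_L f(L)/|Z(L)|$, where $L$ runs over the simple objects above and $K$ depends only on $r$.
\end{Lemma}

\begin{proof}
Each such $c$ gives a stability condition by (D3). We compare $c<c'<c+1$, with hearts $\cH^p$ and $\cH^{p'}$. Let $(\mathcal T,\mathcal F)$ be the torsion pair in $\cH^p$ whose tilt is $\cH^{p'}$. Nonzero objects of $\mathcal T$ have phase in $(c',c+1)$, and those of $\mathcal F$ have phase in $(c,c')$. Since $\mathcal T$ is closed under quotients and $\mathcal F$ under subobjects, this is the Harder--Narasimhan torsion pair at $c'$. So the two stability conditions agree, and continuity follows. For the estimate, choose $c$ at distance at least $2\delta$ from all $\vartheta_k+\ZZ$. The simple objects then have charges in a sector of angle $\pi(1-2\delta)$.
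\end{proof}

\subsection{A maximum principle}
Let $\perp$ be a relation between objects of $\cD$ which is invariant under simultaneous shifts and closed under extensions in each variable. Assume that $\cD^{\le0}\perp\cD^{\ge1}$ for the standard t-structure. The basic example is the vanishing of $\Hom$. Put
\[
d(\sigma,\sigma')=\sup\{\phi-\phi':\ E\not\perp E'\text{ for some }E\in\cP(\phi),\ E'\in\cP'(\phi')\}.
\]

\begin{Lemma}\label{lem:sub}
Let $\sigma_z,\sigma'_z$ be holomorphic families over an open subset of $\CC$.
\begin{enumerate}
\item If $f_z=\ell$, or $f_z=|Y_z|$ with $Y_z$ holomorphic, then $\log\|f_z\|_{\sigma_z}$ is subharmonic.
\item If $d(\sigma_z,\sigma'_z)$ is bounded above, then it is subharmonic.
\end{enumerate}
\end{Lemma}

\begin{proof}
Both functions are continuous by (D1). Suppose (1) fails. Then there are a closed disc and a harmonic function $g$ such that $\log\|f_z\|-g$ has a larger maximum on the disc than on its boundary. For small $\eta>0$ consider
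\[
\Psi(z,E)=\log\frac{f_z(E)}{|Z_z(E)|}-g(z)+\eta|z|^2-\eta\log|Z_z(E)|,\qquad E\ \ \sigma_z\text{-semistable}.
\]
Its supremum over the disc still exceeds its supremum over the boundary.

Along a maximising sequence $(z_j,E_j)$ the numbers $|Z_{z_j}(E_j)|$, and hence $\ell(E_j)$, are bounded. So we may assume that $\ell(E_j)$ and $\ch(E_j)$ are constant and that $z_j\to z_0$. The $\sigma_{z_0}$-Harder--Narasimhan factors of $E_j$ have only finitely many possible classes, and the spread of their phases tends to $0$. Thus $E_j$ is $\sigma_{z_0}$-semistable for large $j$, and the supremum is attained at a pair $(z_0,E)$ with $z_0$ interior.

This $E$ is stable. Otherwise one of its Jordan--H\"older factors would have a ratio $f/|Z|$ at least as large, and a smaller $|Z|$. So $E$ is stable near $z_0$, and the strictly subharmonic function $\Psi(\cdot,E)$ has a local maximum. This is a contradiction.

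For (2), run the same argument with
\[
\phi_z(E)-\phi'_z(E')-g(z)+\eta|z|^2-\eta\log|Z_z(E)Z'_z(E')|
\]
on semistable pairs with $E\not\perp E'$. If $E\not\perp E'$, the same holds for some pair of Jordan--H\"older factors, so a maximising pair is stable.
\end{proof}

Let $\Sigma\subset\RR$ be finite, let $X=\{\Im z\ge0\}\setminus\Sigma$, and put
\[
h(z)=-\ii+\sum_{p\in\Sigma}\frac1{z-p}.
\]
Note that $\Im h\le-1$ on $X$, with equality at real points. A continuous family $(\sigma_z)_{z\in X}$ is \textbf{tempered} if
\begin{itemize}
\item its central charge is rational in $z$ and has no poles in $X$;
\item the phases of the objects of the standard heart are uniformly bounded;
\item $\|\ell\|_{\sigma_z}\le K|(z+\ii)h(z)|^N$ for some $N$.
\end{itemize}
For tempered families the functions of Lemma \ref{lem:sub} grow at most logarithmically near $\Sigma$ and $\infty$. The Phragm\'en--Lindel\"of theorem then gives the following.

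\begin{Lemma}\label{lem:PL}
Let $\sigma,\sigma'$ be tempered. Let $f_z$ be $\ell$, or $|Y_z|$ with $Y$ rational and without poles in $X$. Let $g$ be a rational function without zeros or poles in $X$. If one of the inequalities
\[
\|f_z\|_{\sigma_z}\le|g(z)|,\qquad d(\sigma_z,\sigma'_z)\le K
\]
holds at all real points of $X$, then it holds on $X$.
\end{Lemma}

Taking one of the families to be constant, we see that bounds on phases can also be checked at real points.

\subsection{Descent}
The next lemma is modelled on the inducing constructions of \cite{Po,MMS}; see also \cite{Li}. The new point is that its hypothesis concerns only the boundary.

\begin{Lemma}\label{lem:desc}
Let $F:\cD\to\cD'$ be t-exact for the standard t-structures, with $\ell(M)\le K\ell(FM)$ and with $\ch\circ F$ a linear function of $\ch$. Let $\sigma'$ be a tempered family on $\cD'$ which is real at real points. Suppose that for each real $t\in X$ some bounded t-structure on $\cD$ makes $F$ t-exact for the heart $\cP'_t(0)$. Then $\sigma_z=(Z'_z\circ F,F^{-1}\cP'_z)$ is a tempered family on $\cD$.
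\end{Lemma}

\begin{proof}
For $N,N'\in\cD'$ write $N\perp N'$ if, for all maps $N\to FM\to N'$, there is a triangle $M_1\to M\to M_2$ such that the first map factors through $FM_1$ and the second through $FM_2$. Applying the definition twice shows that $\perp$ is closed under extensions in each variable. If $F$ is t-exact for a pair of t-structures, truncation of $M$ shows that $\cD'^{\le0}\perp\cD'^{\ge1}$. So $d(\sigma'_t,\sigma'_t)\le0$ at real points, and hence on $X$ by Lemma \ref{lem:PL}.

At real points $\sigma_t$ is a stability condition. Whenever $\sigma_z$ is one, $\|\ell\|_{\sigma_z}\le K\|\ell\|_{\sigma'_z}$. So it suffices to show that if $\sigma_{z_0}$ is a stability condition, then its deformation $\tau$ with charge $Z'_zF$ equals $\sigma_z$, for $z$ in a neighbourhood of $z_0$ of locally uniform size.

Let $E$ be $\tau$-semistable of phase $\phi$. The functor $F$ is exact and faithful from $\cB=\cP_{z_0}((\phi-\frac12,\phi+\frac12])$ to the corresponding heart $\cB'$. The $\sigma'_z$-phases of $FE$ are close to $\phi$. Suppose that $FE$ is not semistable, and let $N\to FE\to N'$ split off its top factor. This sequence is exact in $\cB'$, and $N\perp N'$. Take $M_1\to E$ as in the definition of $\perp$, and let $E_1$ be the image of $H^0_{\cB}(M_1)\to E$. Then $FE_1=N$. The objects $E_1$ and $E/E_1$ have phases close to $\phi$, because their images under $F$ do. Since $Z'_z(N)$ has phase larger than $\phi$, this contradicts the semistability of $E$. So $F$ preserves semistable objects and their phases. As $F$ is conservative, $\tau=\sigma_z$.
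\end{proof}

\section{A combinatorial model}\label{sec:model}

\subsection{Words and real parameters}
Let $V$ be a set with $n$ elements. A \textbf{word} is an ordering of $V\sqcup\{\infty\}$. Write $\ba\to\bb$ if every letter to the right of $\infty$ in $\ba$ is also to its right in $\bb$. Let $A$ be the algebra with basis $\psi_{\bb\ba}$, for $\ba\to\bb$. The product $\psi_{\bc\bb}\psi_{\bb\ba}$ is $\psi_{\bc\ba}$ if no two letters of $V$ change order twice, and is $0$ otherwise. Thus a module is a family of spaces $M_\ba$ with maps which cross adjacent letters. The crossings square to zero and satisfy the braid relations, and letters cross $\infty$ only from left to right. All modules in this section are finite-dimensional.

A \textbf{head} of a word is the set of letters in a nonempty initial segment not containing $\infty$. A \textbf{tail} is defined in the same way with terminal segments. For $\emptyset\ne S\subseteq V$, let $\Res_{S|}$ and $\Res_{|S}$ be the restrictions to the words having $S$ as a head and as a tail, respectively. Both kinds of words are indexed by pairs consisting of an ordering of $S$ and a word on $V\setminus S$, and both functors land in modules over the same algebra. For such a module $N$ put
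\[
(\Ind_SN)_\ba=N_{(\ba|_S,\ \ba|_{S^c})},\qquad S^c=(V\setminus S)\sqcup\{\infty\}.
\]
Moving a letter of $S$ past a letter of $S^c$ acts as the identity if it moves to the right, and as zero if it moves to the left. The exact functor $\Ind_S$ is left adjoint to $\Res_{S|}$ and right adjoint to $\Res_{|S}$.

For $x\in\CC^V$ put $x_S=\sum_{k\in S}x_k$ and $|x|=\sum|x_k|$. A real $x$ is \textbf{regular} if $x_S\ne0$ for all nonempty $S$. In this section $C=\RR^V_{>0}$. For real $x$, a word is \textbf{$x$-bounded} if $x_S\le0$ for all its heads and $x_S\ge0$ for all its tails. Let $D_x\subset D^b(A)$ consist of the complexes whose cohomology is supported on $x$-bounded words. Let $\cN$ be the thick subcategory generated by the images of all $\Ind_S$, and put $\cD_V=D^b(A)/\cN$.

\begin{Lemma}\label{lem:wall}
For regular $x$, the functor $D_x\to\cD_V$ is an equivalence.
\end{Lemma}

\begin{proof}
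Let $x$ be any real point, and let $x^\pm=x\pm\epsilon\omega$ with $\omega\in C$ and $\epsilon>0$ small. Call $S$ null if $x_S=0$. A word is $x^+$-bounded if and only if it is $x$-bounded and has no null head. The same holds for $x^-$ and tails. Let $\cN_x$ be the triangulated subcategory generated by those $\Ind_SN$, with $S$ null, which lie in $D_x$. By adjunction,
\[
\Hom(\cN_x,D_{x^+})=0=\Hom(D_{x^-},\cN_x).
\]

Let $M\in D_x$, and choose a maximal null $S$ with $N=\Res_{S|}M\ne0$. Let $(\bu,\bv)$ be in the support of $H^*(N)$. The initial segments of $\bu$ have sum $\le0$ and its terminal segments have sum $\ge0$. The word $\bv$ is $x$-bounded, and by maximality it has no null head. So every shuffle of $\bu$ and $\bv$ is $x$-bounded, and its null heads are contained in $S$. Also $\Res_{S|}\Ind_SN=N$. Passing to the cone of $\Ind_SN\to M$ therefore removes the null head $S$ and introduces only smaller ones.

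By induction, $M$ is an extension of an object of $D_{x^+}$ by an object of $\cN_x$. The argument with tails is dual. Hence $D_{x^+}\cong D_x/\cN_x\cong D_{x^-}$, compatibly with the functors to $\cD_V$. For $x=0$ this proves the lemma for the chamber $C$. Every regular point is joined to $C$ by a line of direction $\omega$, so the general case follows by crossing finitely many walls.
\end{proof}

Let $\cA_x\subset\cD_V$ be the heart consisting of the modules supported on $x$-bounded words. It depends only on the chamber of $x$. The standard heart is the one for $C$, whose bounded words are those beginning with $\infty$. We compute $\ell$ and $\ch$ on representatives in this chamber. For $M\in D^b(A)$ put
\begin{equation}\label{eq:Zmodel}
Z_x(M)=\sum_\ba\chi(M_\ba)\,q_\ba(x),\qquad
q_\ba(x)=\prod_{S\text{ head of }\ba}\frac1{-x_S}\prod_{S\text{ tail of }\ba}\frac1{x_S}.
\end{equation}

This function vanishes on $\cN$. Indeed, for independent variables, the product of $1/x_T$ over all nonempty terminal segments $T$ is multiplicative for the shuffle product. Multiply this identity by the sum of all the variables, and then set $x_\infty=-x_V$. This shows that $\sum q_\ba=0$, where $\ba$ runs over the shuffles of $\bu$ and $\bv$.

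So $Z_x$ is defined on $\cD_V$, and it is positive on $\cA_x$. Let $\rho_x$ be the resulting real stability condition. Since there are finitely many chambers and simple objects,
\begin{equation}\label{eq:supp}
\ell(E)\le K|x|^nZ_x(E)\qquad(E\in\cA_x),
\end{equation}
and the hearts $\cA_x$ are at bounded distance from the standard one.

\subsection{Deletion and contraction}
For $k\in V$, the crossings $\psi_k:M_{\bu k\infty\bv}\to M_{\bu\infty k\bv}$ form a morphism of modules for the set $V\setminus k$. Let $\Phi_kM$ be its cone. The functor $\Phi_k$ preserves $\cN$ and maps $D_x$ into the corresponding category for $V\setminus k$. In particular it induces $\Phi_k:\cD_V\to\cD_{V\setminus k}$. For $J\subseteq V$ put
\[
\cD_{V,J}=\{M\in\cD_V:\ \Phi_lM=0\text{ for all }l\notin J\}.
\]
Each $\cA_x$ restricts to a heart $\cA_{x,J}$ of $\cD_{V,J}$, consisting of the modules in which $\psi_l$ is invertible for $l\notin J$. So $\rho_x$ restricts too.

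On such a module we use $\psi_l^{-1}$ as the leftward crossing of $l$ with $\infty$. The braid relations which involve it are rearrangements of the given ones. Hence $\psi_{\bb\ba}$ is defined, with the same multiplication rule, as soon as the condition $\ba\to\bb$ holds for the letters of $J$. When we speak of submodules in $\cA_{x,J}$, we mean submodules for these operators.

Fix $k\in J$, and write
\[
\cD=\cD_{V,J},\qquad \cD''=\cD_{V,J\setminus k},\qquad \cD'=\cD_{V\setminus k},\qquad \Phi=\Phi_k .
\]
Thus $\cD''$ is the kernel of $\Phi:\cD\to\cD'$. Primes will indicate the category to which a heart or a central charge belongs. Put $Y_x=Z'_x\circ\Phi$.

\begin{Lemma}\label{lem:adm}
The subcategory $\cD''$ is admissible in $\cD$.
\end{Lemma}

\begin{proof}
No arrow leaves the set of words beginning with $\infty$. So $\cD_V$ is the derived category of modules supported on these words, and we may drop $\infty$ from the notation. Then $\cD$ consists of the complexes with cohomology on words whose first letter is in $J$. Restriction $\Res_{S|}$ to the words beginning with the letters of $S$ has two exact adjoints. They are given by the formula for $\Ind_S$, with the identity crossings going to the right or to the left.

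An object $M\in\cD$ lies in $\cD''$ if and only if $\Res_{S|}M=0$ for all nonempty $S\subseteq(V\setminus J)\cup\{k\}$. Otherwise choose a maximal such $S$ with $N=\Res_{S|}M\ne0$. If $(\bu,\bv)$ is in the support of $H^*(N)$, then $\bu$ begins with $k$, and $\bv$ is empty or begins with a letter of $J\setminus k$. So both adjoints send $N$ into $\cD$. The resulting objects are respectively left and right orthogonal to $\cD''$. As in Lemma \ref{lem:wall}, taking the cone of the counit or of the unit removes $S$ and introduces only smaller sets. Induction gives both semiorthogonal decompositions.
\end{proof}

Let $x$ be regular and $u=|u|e^{\pi\ii\vartheta}$ with $-1<\vartheta<0$. By (D3) there is a stability condition $\tau_{x,u}$ on $\cD$ with central charge $Z_x+uY_x$ and with $\cP((\vartheta,\vartheta+1])=\cA_{x,J}$. The phase on this heart is a strictly decreasing function of $Y_x/Z_x$, and it is $0$ when $Y_x=0$.

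\begin{Lemma}\label{lem:stable}
Let $E\in\cA_{x,J}$ be $\tau_{x,u}$-stable.
\begin{enumerate}
\item If $Y_x(E)=0$, then $\Phi E=0$.
\item If $Y_x(E)<0$, then $E$ vanishes on the words with $k$ to the right of $\infty$, and is generated by the spaces $E_\bff$ with $\bff=\bu k\infty\bv$.
\item If $Y_x(E)>0$, then $E$ vanishes on the words with $k$ to the left of $\infty$, and each $E_\ba$ embeds in the sum of the spaces $E_\bff$ with $\bff=\bu\infty k\bv$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $Y_x(E)=Z'_x(\coker\psi_k)-Z'_x(\ker\psi_k)$. Suppose that $Y_x(E)\le0$ and $\ker\psi_k\ne0$, and let $E_1$ be the submodule generated by $\ker\psi_k$. Any operator from $\bu k\infty\bv$ to a word with $k$ to the right of $\infty$ factors through $\psi_k$. So $E_1$ vanishes on such words, and $Y_x(E_1)=-Z'_x(\ker\psi_k)\le Y_x(E)$. As $Z_x(E_1)\le Z_x(E)$, stability forces $E_1=E$, and then $Y_x(E)<0$. This proves (1) and (2).

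For (3), let $E_1$ be the largest submodule whose components at the words $\bu\infty k\bv$ lie in the image of $\psi_k$. It contains $E_\ba$ whenever $k$ is to the left of $\infty$ in $\ba$. Hence $Y_x(E/E_1)=Z'_x(\coker\psi_k)\ge Y_x(E)$, and stability forces $E_1=0$.
\end{proof}

Now fix a line $x(z)=b+z\omega$, with $b\in\RR^V$ and $\omega\in C$. Let $\Sigma$ be the set of zeros of the functions $x(z)_S$. We call the line \textbf{generic} if different sets $S$ have different zeros. We abbreviate $Z_{x(z)}$ to $Z_z$, and so on.

\begin{Lemma}\label{lem:sign}
Let the line be generic and let $c>0$. Then $\|h(t)Y_t\|_{\tau_{t,ch(t)}}$ is bounded for $t\in\RR\setminus\Sigma$, locally uniformly in $c$.
\end{Lemma}

\begin{proof}
For a stable $E\in\cA_{t,J}$ with $Y_t(E)\ne0$, put $r=Z_t(E)/Y_t(E)$. We must bound $|h|/|r+ch|$. The denominator is at least $c$, so only points $t$ near some $p\in\Sigma$ matter. Let $S$ be the set which is null at $p$.

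Suppose that $t$ is slightly larger than $p$, so that $\Re h$ is large and positive. It suffices to show that $r\ge-K$. Assume then that $Y_t(E)<0$, and use Lemma \ref{lem:stable}(2). For a bounded word $\ba$, the function $q_\ba$ is positive. It is comparable to $1/(t-p)$ if $S$ is a tail of $\ba$, and to $1$ otherwise. The same holds for the weights with which the numbers $\dim E_\bff$ enter $|Y_t(E)|$.

We always have $\dim E_\ba\le\sum_\bff\dim E_\bff$. Suppose that $S$ is a tail of $\ba$ and $E_\ba\ne0$. Then $k\notin S$, and $\psi_{\ba\bff}=\psi_{\ba\bff'}\psi_{\bff'\bff}$, where $\bff'$ is obtained from $\bff$ by moving the letters of $S$ to the right end. So the sum may be restricted to those $\bff$ having $S$ as a tail. Hence $Z_t(E)\le K|Y_t(E)|$.

For $t$ slightly smaller than $p$ we need $r\le K$. This follows in the same way from Lemma \ref{lem:stable}(3), by moving $S$ to the left end.
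\end{proof}

\subsection{Complex parameters}

\begin{Proposition}\label{prop:line}
On a generic line there is a tempered family on $\cD_{V,J}$, with central charge $Z_z$, which equals $\rho_{x(t)}$ at real points.
\end{Proposition}

\begin{proof}
We use induction on $|V|$, and then on $|J|$. If $V=\emptyset$ the family is constant. If $J=\emptyset\ne V$ the category is zero. Otherwise choose $k\in J$, and let $\sigma''$ and $\sigma'$ be the families on $\cD''$ and $\cD'$ given by induction. We shall construct a family with charge $Z_z+c\,h(z)Y_z$ for a large $c$, and then move $c$ to $0$.

\emph{Step 1: the quotient.} Let $\bar\cD={}^\perp\cD''\cong\cD/\cD''$. For real $t$, let $\cH_t$ be the heart $\cP((-1,0])$ of $\tau_{t,u}$. By Lemma \ref{lem:stable}, $\Phi$ maps $\cH_t$ into $\cA'_t$, and $\cH_t\cap\cD''=\cA''_t$. So $\cH_t$ induces a heart $\bar\cA_t$ on $\bar\cD$, on which $\Phi$ is exact and faithful. This heart has finite length and finitely many simple objects, and it depends only on the chamber. We take the one for $C$ as standard. Lemma \ref{lem:desc} gives a tempered family $\bar\sigma$ on $\bar\cD$ with charge $Y_z$.

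Let $L\in\cD$ be a fixed object with $0\ne\Phi L\in\cA'_t[j]$ for $t$ in a component of $\RR\setminus\Sigma$. By genericity each $q_\ba(x(t))$ has $n$ simple poles, so $|Z_t(L)|\le K|h(t)|(1+|t|)^{-n}$. By positivity, $|Y_t(L)|\ge K^{-1}(1+|t|)^{1-n}$. Hence
\begin{equation}\label{eq:ratio}
|Z_t(L)|\le K|h(t)Y_t(L)|
\end{equation}
on that component. Apply this to the simple objects of the hearts $\bar\cA_t$. Lemma \ref{lem:PL} then gives $\|Z_z\|_{\bar\sigma_z}\le K|h(z)|$ on $X$.

\emph{Step 2: gluing.} We use the simplest case of the gluing in \cite{CP}. Choose a large integer $m$, and then a large $\Lambda>0$. Put $u=\Lambda e^{\pi\ii m}h(z)$, with argument $\pi m+\arg h(z)$, where $-\pi<\arg h<0$. By Step 1 and (D1), we can deform $\bar\sigma_z$ to the charge $Y_z+Z_z/u$. We then multiply the charge by $u$, which raises phases by $(\arg u)/\pi$.

All phases in $\sigma''$ and $\bar\sigma$ are uniformly comparable with cohomological degrees. So if $m$ is large, then $\Hom(E'',\bar E[j])=0$ for $j\le1$ whenever $E''\in\cD''$ and $\bar E\in\bar\cD$ are semistable and the phase of $E''$ is at least the new phase of $\bar E$. Also $\Hom(\bar\cD,\cD'')=0$. Therefore the direct sums of semistable objects of equal phase form a slicing of $\cD$. We obtain a tempered family on $\cD$ with charge $Z_z+uY_z$.

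\emph{Step 3: a path on the boundary.} Let $c$ move clockwise along $|c|=\Lambda$ from argument $\pi m$ to argument $0$, and then along $(0,\Lambda]$. For real $t$ we define a stability condition $\sigma_{t,c}$ with charge $Z_t+uY_t$, where $u=ch(t)$.

On the segment we take $\tau_{t,u}$. On the circle we apply Lemma \ref{lem:perv} to $\cD''\subset\cD$, with layers $\cA''_t$ and $\bar\cA_t$ and with $\vartheta=(0,(\arg u)/\pi)$. Only finitely many simple objects are involved. So by \eqref{eq:ratio} the charge is adapted when $\Lambda$ is large, and $\|hY\|$ is uniformly bounded.

These definitions fit together. For $|u|=\Lambda|h(t)|$ and $\arg u=-\pi/2$, both have $\cP((-1,0])=\cH_t$. By uniqueness of lifts they agree for all $\arg u\in(-\pi,0)$. At the start of the path, $\sigma_{t,c}$ is the stability condition of Step 2, since the hearts of the latter are glued from $\cA''_t$ and $\bar\cA_t$ with the same shifts. Together with Lemma \ref{lem:sign}, we have shown that $\|h(t)Y_t\|_{\sigma_{t,c}}$ is bounded, uniformly in $t$, on each compact part of the path.

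\emph{Step 4: continuation.} Suppose that for some $c$ the boundary values $\sigma_{t,c}$ extend to a tempered family. By Lemma \ref{lem:PL}, the same bound for $\|hY\|$ holds on all of $X$. By (D1) we can then change $c$ by a definite amount, simultaneously for all $z$. The result is again tempered, and it has the required boundary values by uniqueness of lifts. Starting from Step 2, we obtain tempered families $\sigma_{z,c}$ for all $c\in(0,\Lambda]$.

For such $c$ and for $E\in\cA_{t,J}$ we have $|Z_t(E)+ch(t)Y_t(E)|\ge Z_t(E)/|h(t)|$. So \eqref{eq:supp} and Lemma \ref{lem:PL} give
\[
\|\ell\|_{\sigma_{z,c}}\le K|h(z)|\,|z+\ii|^n,
\]
with $K$ independent of $c$. The bounds on phases are independent of $c$ for the same reason. By (D2), the limit $c\to0$ exists. It is tempered, and its boundary values are $\rho_{x(t)}$.
\end{proof}

Let $\Omega_V\subset\CC^V$ be the union of the tube $\{\Im x\in C\}$ and the set of regular real points.

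\begin{Theorem}\label{thm:model}
There is a continuous family $(\sigma_x)_{x\in\Omega_V}$ on $\cD_V$ with central charge $Z_x$, which equals $\rho_x$ at real points. Its phases are uniformly bounded on the standard heart, and $\|\ell\|_{\sigma_x}\le K|x|^n$.
\end{Theorem}

\begin{proof}
On a generic line we have $|x(t)|\le|t+\ii|\,|b+\ii\omega|$. So \eqref{eq:supp} and Lemma \ref{lem:PL} give $\|\ell\|\le K|z+\ii|^n|b+\ii\omega|^n$ for the family of Proposition \ref{prop:line}. This constant, and the bounds on phases, do not depend on the line.

For $x=b+\ii\omega$, consider the path $b+z\omega$, where $z$ runs along the segment from a large real number to $\ii$. For a dense set of $x$ it lifts, with these bounds. By (D2) it lifts for all $x$, and the endpoint $\sigma_x$ is continuous in $x$. Near a regular real point $x_0$, the deformation of $\rho_{x_0}$ agrees with $\sigma_x$ on all generic lines, and hence everywhere. This gives continuity on $\Omega_V$.
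\end{proof}

\section{From the model to KLR algebras}\label{sec:KLR}

Fix $\beta=\lambda-\mu$, of height $n$. From now on $C\subset\fh_\RR$ is the dominant chamber again.

\subsection{Adding a framing strand}
Add a vertex $\infty$ to the Dynkin diagram, with $Q_{i\infty}(u,v)=u^{\lambda_i}$. Let $\hat R$ be the KLR algebra of weight $\alpha_\infty+\beta$, modulo the central dot on the strand $\infty$. Its modules which are supported on words beginning with $\infty$ are exactly the $R^\lambda_\beta$-modules. Let $\cD_1\subset D(\hat R)$ consist of the complexes whose total cohomology is finite-dimensional and supported on these words.

\begin{Lemma}\label{lem:strat}
The functor $D^b(\cL_\mu)\to\cD_1$ is an equivalence.
\end{Lemma}

\begin{proof}
It suffices to show that $\Ext^{>0}_{\hat R}(P,M)=0$ for $P,M\in\cL_\mu$ with $P$ projective. We use induction on $n$, and may assume that $P=F_iP'$ with $P'$ projective. Let $P_i=\Bbbk[y]$ be the free module for one strand of colour $i$, and let $\circ$ denote the induction product. We use a form of the exact sequence of Kang and Kashiwara \cite{KK}:
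\[
0\to P_i\circ P'\xrightarrow{\ \kappa\ }P'\circ P_i\to F_iP'\to0 .
\]

To construct it, note that the words of $P'\circ P_i$ which do not begin with $\infty$ begin with $i$. By the Mackey filtration, the restriction of $P'\circ P_i$ to these words is $P_i\boxtimes P'$. Adjunction gives $\kappa$. Its cokernel is the largest quotient supported on words beginning with $\infty$, which is $F_iP'$.

The source and the target of $\kappa$ are free $\Bbbk[y]$-modules of the same finite rank. The intertwiners of \cite[\S1.3]{KKK} give $\Bbbk[y]$-linear homomorphisms between them in both directions. Their composite is induced by the product of the $Q_{ij}(y,y_a)$ over the strands $a$ of colour $j\ne i$. This polynomial has invertible leading coefficient in $y$, so the intertwiner $P_i\circ P'\to P'\circ P_i$ is injective. By adjunction its image lies in that of $\kappa$. So $\kappa$ has full rank and is injective.

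Finally, $\Ext^*(P_i\circ P',M)=0$ and $\Ext^*(P'\circ P_i,M)=\Ext^*(P',E_iM)$. The claim follows by induction.
\end{proof}

\subsection{The associated graded algebra}
Filter $\hat R$ by the number of crossings, and let $\hat R_0$ be the associated graded algebra. By the basis theorem, its defining relations say that crossings square to zero, that they satisfy the braid relations, and that dots slide through them. Let $\cD_0$ be the analogue of $\cD_1$ for graded $\hat R_0$-modules.

Choose a set $V$ with a colouring of total weight $\beta$. For $x\in\fh$ put $x_k=\alpha_i(x)$, where $i$ is the colour of $k\in V$. Let $\Omega=C\cup\{x\in\fh:\Im x\in C\}$.

\begin{Proposition}\label{prop:gr}
There is a continuous family $(\sigma^\circ_x)_{x\in\Omega}$ on $\cD_0$, with central charge \eqref{eq:Z}, which is invariant under the grading shift. Over $C$ it is real, with the standard heart.
\end{Proposition}

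\begin{proof}
An $\hat R_0$-module $M$ gives an $A$-module $FM$. Its space at $\ba$ is the word space of $M$ for the sequence of colours of $\ba$. We forget the grading, the dots, and the leftward crossings with $\infty$. The functor $F$ is exact and faithful. Pulling back \eqref{eq:Zmodel} gives a constant positive multiple of \eqref{eq:Z}.

For $0<\gamma\le\beta$, let $\Ind_\gamma$ be induction from the parabolic subalgebra of the words having a head of weight $\gamma$. It is a direct sum over shuffles, and because of the relations of $\hat R_0$ it is given by the same formula as $\Ind_S$. So it has the same two adjunctions, up to grading shift, and $F\Ind_\gamma=\bigoplus_S\Ind_SF$, where $S$ runs over the subsets of weight $\gamma$.

The proof of Lemma \ref{lem:wall} now applies verbatim to graded $\hat R_0$-modules, with weights $\gamma$ in place of sets $S$. It identifies $\cD_0$ with the quotient by the induced objects. For each real $x$ which is regular in $\RR^V$, it gives a t-structure on $\cD_0$ for which $F:\cD_0\to\cD_V$ is t-exact with respect to $\cA_x$.

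Theorem \ref{thm:model} restricts to a tempered family on every line $b+z\omega$ with $b\in\fh_\RR$ and $\omega\in C$, generic or not. Lemma \ref{lem:desc} shows that this family induces one on $\cD_0$. The induced stability conditions are continuous in $x\in\Omega$, because the original ones are.
\end{proof}

\subsection{Semistable reduction}
We pass from $\cD_0$ to $\cD_1$ by Langton's elementary modifications \cite{La}. Compare their use for stability conditions in \cite{BLMNPS}.

Let $\tilde R$ be the Rees algebra of $\hat R$, a Noetherian graded algebra which is free over $\Bbbk[\hbar]$. Consider complexes $\tilde E$ of graded $\tilde R$-modules whose total cohomology is finitely generated over $\Bbbk[\hbar]$ and supported on words beginning with $\infty$. Such a complex has a generic fibre $E\in\cD_1$ at $\hbar=1$, and a derived special fibre $G\tilde E\in\cD_0$ at $\hbar=0$. We call $\tilde E$ a \textbf{model} of $E$. We have $\ch(E)=\ch(G\tilde E)$ and $\ell(E)\le\ell(G\tilde E)$. Write $\langle j\rangle$ for the shift which raises internal degrees by $j$.

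The graded $\Bbbk[\hbar]$-module $\bigoplus_j\Hom(\tilde E,\tilde E'\langle j\rangle)$ is bounded below. Its reduction at $\hbar=1$ is $\Hom(E,E')$, and its reduction at $\hbar=0$ embeds in $\bigoplus_j\Hom(G\tilde E,G\tilde E'\langle j\rangle)$. This has two consequences. Morphisms lift to models after a grading shift. Also, if the last space vanishes then $\Hom(E,E')=0$.

\begin{Theorem}\label{thm:tube}
There is a continuous family $(\sigma_x)_{x\in\Omega}$ on $D^b(\cL_\mu)$, with central charge \eqref{eq:Z}, which is real with heart $\cL_\mu$ over $C$.
\end{Theorem}

\begin{proof}
Say that $\sigma\in\Stab(\cD_1)$ \emph{specialises} to $\sigma^\circ_x$ if its charge is $Z_x$, and every $\sigma$-semistable object has a model whose special fibre is semistable of the same phase. In this case $\|\ell\|_\sigma\le\|\ell\|_{\sigma^\circ_x}$. Testing against semistable objects, we also get:
\begin{itemize}
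\item[$(*)$] the $\sigma$-phases of $E$ lie in any interval containing the $\sigma^\circ_x$-phases of $G\tilde E$.
\end{itemize}
So $\sigma$ is determined by $x$. For $x\in C$ the standard real stability condition specialises to $\sigma^\circ_x$, as one sees by taking Rees modules. As in Lemma \ref{lem:desc}, it remains to show that for $x'$ near $x$ the deformation $\sigma'$ of $\sigma$ specialises to $\sigma^\circ_{x'}$.

Let $E$ be $\sigma'$-semistable of phase $\phi$. Assembling models of its $\sigma$-Harder--Narasimhan factors, we get a model whose special fibre has $\sigma^\circ_{x'}$-phases in a small interval around $\phi$. Among all such models, the top factor $N$ of the special fibre has only finitely many possible classes, because $|Z_{x'}(N)|\le2|Z_{x'}(E)|$. Choose a model $\tilde E_0$ for which the pair (phase of $N$, $|Z_{x'}(N)|$) is lexicographically minimal. Write $N\to G\tilde E_0\to N'$, and suppose that $N'\ne0$.

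Let $\tilde E_1$ be the fibre of $\tilde E_0\to N'$. It is another model of $E$. There is a triangle
\[
N'\langle1\rangle\to G\tilde E_1\to N,
\]
through whose second map $G\tilde E_1\to G\tilde E_0$ factors. By minimality, the top factor $N_1$ of $G\tilde E_1$ has the same phase as $N$. The kernel of $N_1\to N$ in the abelian category of that phase maps to zero in $G\tilde E_1$, since the phases of $N'$ are smaller. So this kernel vanishes, and minimality shows that $N_1\cong N$. Thus $G\tilde E_1\cong N\oplus N'\langle1\rangle$.

Repeating the construction, we get models $\cdots\to\tilde E_2\to\tilde E_1\to\tilde E_0$. The cone of $\tilde E_{j+1}\to\tilde E_j$ is $N'\langle j\rangle$, and $G\tilde E_j\cong N\oplus N'\langle j\rangle$. In each internal degree this system stabilises. Let $\tilde N$ be its homotopy limit. The cohomology of $\tilde N$ is bounded below in internal degree, and $G\tilde N\to G\tilde E_j\to N$ is an isomorphism for large $j$. By graded Nakayama, $H^*(\tilde N)$ is finitely generated over $\Bbbk[\hbar]$.

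The map $\tilde N\to\tilde E_j$ now gives a triangle $E'\to E\to E''$ of generic fibres, with models whose special fibres are $N$ and $N'\langle j\rangle$. By $(*)$ and (D1), the $\sigma'$-phases of $E'$ and $E''$ are close to $\phi$. But $Z_{x'}(E')=Z_{x'}(N)$ has phase larger than $\phi$, which contradicts the semistability of $E$. Hence $N'=0$, as required.
\end{proof}

\section{Rickard complexes as monodromy}\label{sec:mono}

The function $Z_x$ is homogeneous of degree $-n$. So we can rotate the family of Theorem \ref{thm:tube} by the $\CC$-action, and obtain a holomorphic family $\sigma^\mu$ on
\[
U=\{x\in\fh:\ \Re(e^{\ii\varphi}x)\in C\text{ for some }|\varphi|<\pi/2\}
\]
which is real with heart $\cL_\mu$ over $C$. This is well defined, because the possible $\varphi$ for a given $x$ form an interval.

Every $x\in\fh^\reg$ has a $W$-translate which lies in $U$ and has real part in $\overline C$. Indeed, move $\Re x$ into $\overline C$, and then use its finite stabiliser to make $\Im x$ positive on the simple roots which vanish at $\Re x$. By Lemma \ref{lem:equiv}, it follows that $Z_x$ is holomorphic on $\fh^\reg$.

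\subsection{Turning around a face}
Let $J$ be a subdiagram of finite type. Choose a real $x_0$ with $\alpha_j(x_0)=0$ for $j\in J$ and $\alpha_j(x_0)>0$ otherwise. Let $y$ be the element of the span of the coroots of $J$ with $\alpha_j(y)=1$ for all $j\in J$. Filter $\cL_\mu$ by the Serre subcategories $\cL_{\le k}$ of modules whose words end in at most $k$ letters from $J$. Let $\cH^\pm$ be the perverse heart for this filtration with $p_k=\pm k$.

\begin{Lemma}\label{lem:local}
For small $\epsilon>0$, the path $x_0+\epsilon e^{\pm\pi\ii s}y$, $0\le s\le1$, lifts to $\Stab(D^b(\cL_\mu))$, starting from $\sigma^\mu_{x_0+\epsilon y}$. The lift ends at a real stability condition with heart $\cH^\pm$.
\end{Lemma}

\begin{proof}
For $M\in\cL_{\le k}$, formula \eqref{eq:Z} gives $Z_{x_0+ay}(M)=a^{-k}(c_k(M)+O(a))$. Here $c_k(M)\ge0$, with equality exactly when $M\in\cL_{\le k-1}$. So for small $\epsilon$ the charge is adapted to $\vartheta_k=\mp ks$ along the whole path. Apply Lemma \ref{lem:perv}.
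\end{proof}

\subsection{The main theorem}

\begin{Theorem}\label{thm:main}
The family $\sigma^\mu$ extends uniquely to $\widetilde\fh^\reg$, and $\Theta_i\sigma^\mu_{\tilde x}\in\CC\cdot\sigma^{s_i\mu}_{\theta_i\tilde x}$. For $\mu=0$ the two sides are equal without the $\CC$-action.
\end{Theorem}

\begin{proof}
Apply Lemma \ref{lem:local} with $J=\{i\}$. By Theorem \ref{thm:CR}, $\Theta_i$ takes $\cH^-$ to a shift of $\cL_{s_i\mu}$, and $\Theta_i^{-1}$ does the same for $\cH^+$. By Lemma \ref{lem:equiv}, the central charges match up to a factor $\pm\alpha_i(x)^{\mu_i}$.

The first half of the path lies in $U$, and the second half lies in $s_iU$. So near its midpoint, $\Theta_i^{\mp1}\sigma^\mu_x$ and $\sigma^{s_i\mu}_{s_ix}$ agree up to the $\CC$-action. The midpoint lies on the half-wall
\[
\{\Re\alpha_i=0,\quad \pm\Im\alpha_i>0,\quad \Re\alpha_j>0\text{ for }j\ne i\},
\]
which is a convex subset of $U\cap s_iU$. By uniqueness of lifts, the two families agree near the whole half-wall.

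Consider a point $x$ whose real part is regular, say $\Re(wx)\in C$. Call a local lift of $Z$ near $x$ \emph{standard} if, up to the $\CC$-action, it is the pullback of $\sigma^{w\mu}_{wx}$ by a word in the $\Theta_i^{\pm1}$ lying over $w$. We have shown that a standard lift can be continued along any path whose real part crosses walls one at a time, and that it remains standard.

Now let $x_1\in\fh^\reg$ be arbitrary. Choose $w$ with $wx_1\in U$ and $\Re(wx_1)\in\overline C$, and choose a ball $O\subset\fh^\reg\cap w^{-1}U$ around $x_1$. A standard lift at a point of $O$ can be continued inside $O$ to a point $x$ with $\Re(wx)\in C$. There it visibly extends to all of $O$. By uniqueness of lifts, this extension contains the original germ, and it is standard at every point with regular real part. Since $O$ does not depend on the lift, $\sigma^\mu$ can be continued along every path. The monodromy theorem gives the extension to $\widetilde\fh^\reg$.

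The equivariance holds near the end of the clockwise path, which is a point of $\theta_i^{-1}C$. So it holds everywhere. If $\mu=0$, then $\Theta_i\cH^-=\cL_0$ with no shift. The two central charges agree up to sign and are both positive on $\cL_0$, so they are equal.
\end{proof}

\section{Examples and Applications}

\subsection{Half twists and periodic braids}

\begin{Theorem}\label{thm:half}
Let $J$ be of finite type. Then $\Theta_{w_0^J}$ is a perverse equivalence on $D^b(\cL_\mu)$, for the filtration $\cL_{\le k}$ and with perversity $k$ plus a constant. A simple module $L$ lies in the $k$-th layer if and only if $Z_{x_0+ay}(L)$ has a pole of order $k$ at $a=0$.
\end{Theorem}

\begin{proof}
The second statement was seen in the proof of Lemma \ref{lem:local}. The clockwise path of that lemma ends in $\theta_{w_0^J}^{-1}C$. By Theorem \ref{thm:main}, $\Theta_{w_0^J}$ therefore takes $\cH^-$ to a shift of the standard heart. This is the first statement.
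\end{proof}

In finite type, the scaling action on $\fh^\reg$ lifts to an action of $\CC$ on $\widetilde\fh^\reg$. We write $e^{\pi\ii t}\tilde x$ for the end of the lifted rotation through the angle $\pi t$.

\begin{Theorem}\label{thm:gepner}
Let $\fg$ be of finite type, and suppose that $b\tilde x=e^{\pi\ii t}\tilde x$. Then $\Theta_b\sigma^\mu_{\tilde x}\in\CC\cdot\sigma^{b\mu}_{\tilde x}$. For $\mu=0$,
\[
\Theta_b\,\cP_{\tilde x}(\phi)=\cP_{\tilde x}(\phi+t\hgt(\lambda))\qquad\text{for all }\phi .
\]
\end{Theorem}

\begin{proof}
On a weight category of height $n$, homogeneity of $Z$ and uniqueness of lifts give $\cP_{e^{\pi\ii t}\tilde x}(\phi)=\cP_{\tilde x}(\phi+nt)$. Combine this with Theorem \ref{thm:main}.
\end{proof}

Whenever $w\in W$ has an eigenvector in $\fh^\reg$ with eigenvalue $e^{\pi\ii t}$, some lift $b$ of $w$ satisfies the hypothesis. For $\tilde x=\rho^\vee$ and $t=1$ we get $b=\theta_{w_0}$. The stability condition is then real, and the conclusion is that $\Theta_{w_0}$ is t-exact up to shift.

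\subsection{Examples}

\begin{Example}
Let $\fg$ be simple, with Coxeter number $\mathsf h$, and let $\lambda$ be in the root lattice. Rotating the Coxeter plane through $2\pi/\mathsf h$ realises a product $c$ of all the $\theta_i$. So $D^b(\cL_0)$ has a stability condition whose stable objects are permuted by $\Theta_c$, with phases raised by $2\hgt(\lambda)/\mathsf h$.

For $\fg=\mathfrak{sl}_N$ and $\lambda$ a partition of $N$, the category $\cL_0$ categorifies a Specht module, and $c$ lifts a long cycle. When $\lambda$ is rectangular, it is shown in \cite{HLLY} that the long cycle acts t-exactly up to shift, and Rhoades' theorem on promotion is deduced from this. For an arbitrary shape we see that the long cycle still permutes the stable objects, provided we move from the dominant chamber to a Coxeter eigenvector.
\end{Example}

\begin{Example}
Let $\Bbbk$ have characteristic $p>0$, and take $\fg=\widehat{\mathfrak{sl}}_p$ and $\lambda=\Lambda_0$. The categories $\cL_\mu$ are the module categories of the blocks of all symmetric groups over $\Bbbk$ \cite{BK}. For a Specht module, the coloured hook formula \cite{Nak} turns \eqref{eq:Z} into
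\[
Z_x(S^\nu)=\prod_{H\text{ a hook of }\nu}\Big(\sum_{\square\in H}\alpha_{\operatorname{res}\square}(x)\Big)^{-1}.
\]
Theorem A says that this function is the central charge of a holomorphic family of stability conditions on each block. The equivalences with which Chuang and Rouquier proved Brou\'e's conjecture are obtained by continuing this family around the affine root hyperplanes. The same holds for all blocks of Ariki--Koike algebras.
\end{Example}

\end{document}
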